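\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\R}{\mathcal R}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\begin{document}
\title[The $OUMD_p$ property for Schatten classes]
{The exact range of the operator space $UMD$ property for Schatten classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A theorem of Musat asserts that the Schatten class $S_q$ is $OUMD_p$ for
all $1<p,q<\infty$. Its proof is known to have a gap. We show that the
statement itself is false: $S_q$ is $OUMD_p$ if and only if
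$2p/(p+1)<q<2p$. Sufficiency is known and has a short proof. Necessity
follows from an explicit computation on the free group, transferred to
matrices by Ramsey's theorem. Consequently $OUMD_p$ depends on $p$, and
the column Hilbert space is not $OUMD_p$ for any $p$.
\end{abstract}
\maketitle

\section{Introduction}

A Banach space $B$ is $UMD$ if changing the signs of the differences of a
$B$-valued martingale changes its $L_p$-norm by at most a constant factor.
This condition is the same for all $1<p<\infty$. By theorems of
Burkholder, McConnell and Bourgain, it is equivalent to the boundedness of
the Hilbert transform on $L_p(\mathbb T;B)$; see \cite{HNVW}.

Pisier \cite{P} introduced an analogue for operator spaces, called
$OUMD_p$, in which the martingales are noncommutative. The inequalities of
Pisier and Xu \cite{PX} show that $S_p$ is $OUMD_p$. Two natural questions
are whether $OUMD_p$ depends on $p$ and, as Ruan asked, whether the column
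Hilbert space $C$ has the property.

The main theorem of Musat \cite{Mu} states that $S_q$ is $OUMD_p$ for all
$1<p,q<\infty$. Parcet found a gap in the proof, which is reported by Qiu
\cite{Q}. To treat $q=p'$, the argument needs $0<\theta<1$ and
$1<u,v<\infty$ with
\[
\frac1{p'}=\frac{1-\theta}u+\frac\theta p=\frac{1-\theta}p+\frac\theta v .
\]
Adding the two equations gives $2/p'<1+1/p$, that is, $p<3$. What remains
proved in \cite{Mu} is the range $2p/(p+1)<q<2p$. As far as we know, the
other cases have stayed open.

We do not give a simpler proof of the full statement, because that
statement is false. We prove the following sharp form of it.

\begin{theorem}\label{main}
For $1<p,q<\infty$ the following are equivalent.
\begin{enumerate}
\item $\dfrac{2p}{p+1}<q<2p$.
\item $S_q$ is $OUMD_p$.
\item The Banach space $S_p[S_q]$ is $UMD$.
\end{enumerate}
\end{theorem}

For example, $S_4$ is $OUMD_p$ exactly when $p>2$, so the property depends
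on $p$. We also deduce a negative answer to Ruan's question.

The implications $(1)\Rightarrow(2)\Rightarrow(3)$ are Musat's. We include
their proofs, following the appendix of \cite{Q} for the first. The new
part is $(3)\Rightarrow(1)$. We twist a radial function on the free group
by phases $e^{isc(g)}$, where $2c$ is the rise index of Dicks and
\v Suni\'c \cite{DS}. The resulting operator has a small $L_q$-norm at
$s=\pi$, and the norm grows quickly as $s$ moves away from $\pi$. On the
other hand, (3) limits this growth. For $q\ge2p$ the two estimates are
incompatible.

Some of the tools have close relatives. Our operator norm estimate uses
Haagerup's decomposition \cite{H}, with a square root gain like that in
the strong Haagerup inequality \cite{KS}. Fourier multipliers are
transferred to Schur multipliers in \cite{NR}, using amenability in the
direction that we need. We use instead finite ordered models of the free
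group. Such models were built for one particular order, by another method,
in \cite{GHS}. Our construction combines Day's convexity argument with the
use of Ramsey's theorem as an amenability principle, as in \cite{Pe}.

Section 2 contains the background on mixed norms and on the function $c$.
In Section 3 we derive an inequality on the free group from (3). Section 4
contains the proof of Theorem \ref{main} and its consequences.

\section{Preliminaries}

We write $p'$ for the conjugate exponent, $\tr$ for the unnormalized
trace, and $\R$ for the hyperfinite $II_1$ factor. Let $\M$ be a
hyperfinite von Neumann algebra with a normal faithful (n.f.) tracial
state, and let $E$ be an operator space. We use the following standard
properties of the spaces $L_p(\M;E)$ and $S_p[E]$, for exponents in
$(1,\infty)$; see \cite{P}.
\begin{itemize}
\item They respect subspaces of $E$ and satisfy Fubini's theorem. In
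particular $L_p(\M;L_p(\N))=L_p(\M\otimes\N)$.
\item $[L_{p_0}(\M;E_0),L_{p_1}(\M;E_1)]_\theta
=L_p(\M;[E_0,E_1]_\theta)$ if $\frac1p=\frac{1-\theta}{p_0}+\frac\theta{p_1}$.
\item $S_p[E]^*=S_{p'}[E^*]$.
\item The norm of $S_p^n[E]$ is invariant under multiplication by scalar
unitary matrices. The norm of a block diagonal matrix is the $\ell_p$-sum
of the norms of its blocks.
\end{itemize}
If $p<q$ and $1/r=1/p-1/q$, then by \cite[(3.19)]{DJKR},
\begin{equation}\label{factor}
\|x\|_{S_p^n[S_q^N]}=\inf\bigl\{\|a\|_{2r}\|w\|_q\|b\|_{2r}:
x=(a\otimes1)w(b\otimes1)\bigr\},
\end{equation}
where $a,b\in M_n$ and $w\in M_n\otimes M_N$.

For $A\in M_N$, put $\Delta(A)=\sum_{i,j}A_{ij}\,e_{ij}\otimes e_{ij}$.
The map $\Delta$ is a trace preserving $*$-homomorphism. We always take
the norm $\|\Delta(A)\|$ in $S_p^N[S_q^N]$.

\begin{lemma}\label{delta}
Let $1<p<q<\infty$. Then $\|\Delta(A)\|\le N^{1/p-1/q}\|A\|_q$. If $A=A^*$
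and all diagonal entries of $|A|^q$ are at most $\delta$, then
\[
\tr|A|^q\le N^{1/p'}\delta^{1/q'}\|\Delta(A)\|.
\]
\end{lemma}

\begin{proof}
For the first estimate take $a=b=1$ in \eqref{factor}. For the second, let
$y=\Delta(\sgn(A)|A|^{q-1})$, so that $|y|^{q'}=\Delta(|A|^q)$. If
$\Delta(A)=(a\otimes1)w(b\otimes1)$, H\"older's inequality gives
\[
\tr|A|^q=\tr(\Delta(A)y)\le\|w\|_q\,
\bigl\|(b\otimes1)|y|^{1/2}\bigr\|_{2q'}\,
\bigl\||y|^{1/2}(a\otimes1)\bigr\|_{2q'}.
\]
The Lieb--Thirring inequality (see \cite{A}) states that
$\tr(V^{1/2}WV^{1/2})^t\le\tr(W^tV^t)$ for $V,W\ge0$ and $t\ge1$. Hence
\[
\bigl\||y|^{1/2}(a\otimes1)\bigr\|_{2q'}^{2q'}
\le\sum_i\bigl((aa^*)^{q'}\bigr)_{ii}\bigl(|A|^q\bigr)_{ii}
\le\delta\|a\|_{2q'}^{2q'}\le\delta N^{q'/p'}\|a\|_{2r}^{2q'},
\]
where we used $1/q'-1/r=1/p'$. The same estimate holds for $b$. Now take
the infimum over all factorizations.
\end{proof}

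Let $\F$ be the free group on $\mathsf a,\mathsf b$, and let $|g|$ be the
word length. Norms of elements $X=\sum x_gg$ of $\mathbb C[\F]$ are taken
in the $L_q$-spaces of the group von Neumann algebra, with trace
$\tau(X)=x_1$.

Give the letters $\mathsf a,\mathsf b,\mathsf a^{-1},\mathsf b^{-1}$ the
numbers $d=0,1,2,3$, and put $[\alpha,\beta]=\sgn(d(\alpha)-d(\beta))$.
Following \cite{DS}, set $c(1)=0$ and, for a reduced word
$g=\alpha_1\cdots\alpha_n$,
\[
c(g)=\frac12\sum_{i=1}^n[\alpha_i,\alpha_i^{-1}]
+\frac12\sum_{i=1}^{n-1}[\alpha_i^{-1},\alpha_{i+1}].
\]
For $u,v,w\in\F$, put
\[
o(u,v,w)=c(u^{-1}v)+c(v^{-1}w)+c(w^{-1}u).
\]
The \emph{median} of $u,v,w$ is the vertex common to the three geodesics
joining them in the Cayley tree. Parts (1) and (2) of the next lemma are
from \cite{DS}.

\begin{lemma}\label{rise}
\begin{enumerate}
\item $c(g^{-1})=-c(g)$, and $c(g)\in\Z+\frac12$ for $g\ne1$.
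\item $o(u,v,w)=\pm\frac12$ if $u,v,w$ are distinct, and $o(u,v,w)=0$
otherwise. If the median $m$ is none of $u,v,w$, then $o(u,v,w)$ depends
only on the edges at $m$ which point to $u$, $v$ and $w$.
\item Let $K\ge3$ and $1\le n\le K^2$. At least $3^n$ of the
$4\cdot3^{n-1}$ words of length $n$ satisfy $|c(g)|<K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The number $2c(g)$ is a sum of $2n-1$ signs, and inversion reverses
each of them.

(2) If two of the points coincide, use (1). Otherwise, observe that
\[
c(g^{-1}h)=c(h)-c(g)+\tfrac12[\alpha,\beta]
\]
whenever $g,h$ begin with different letters $\alpha,\beta$. If $g$ or $h$
is trivial, the same holds without the bracket. Apply this to each pair
among $m^{-1}u$, $m^{-1}v$, $m^{-1}w$. If these words are nontrivial, their
first letters $\alpha,\beta,\gamma$ are distinct, and
$2o=[\alpha,\beta]+[\beta,\gamma]+[\gamma,\alpha]=\pm1$. If one of them is
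trivial, a single bracket remains.

(3) Put $e_i=d(\alpha_i^{-1})-d(\alpha_{i+1})$ and $\xi_i=2\sgn e_i-e_i$.
Since $2[\alpha,\alpha^{-1}]=d(\alpha)-d(\alpha^{-1})$, the definition of
$c$ telescopes to
\[
4c(g)=d(\alpha_1)-d(\alpha_n^{-1})+\xi_1+\dots+\xi_{n-1}.
\]
Given $\alpha_i$, the three choices of $\alpha_{i+1}$ give
$e_i\equiv1,2,3\pmod4$, and hence $\xi_i=1,0,-1$. So for a uniformly
random word of length $n$, the $\xi_i$ are independent and centered. The
$L_2$-norm of $c(g)$ is therefore at most $(3+\sqrt n)/4\le K/2$. By
Chebyshev's inequality, $|c(g)|\ge K$ has probability at most $1/4$.
\end{proof}

Define a relation on $\F\times\Z$ by
\begin{equation}\label{order}
(u,k)<(v,l)\quad\Longleftrightarrow\quad l-k+c(u^{-1}v)>0 .
\end{equation}
The quantity on the right is antisymmetric, lies in $\frac12\Z$, and
vanishes only when $(u,k)=(v,l)$. By Lemma \ref{rise}(2), it is additive
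along a triple of points up to an error of at most $\frac12$. Thus
\eqref{order} is a total order. It is invariant under the action
$g(u,k)=(gu,k)$ of $\F$.

\section{The $OUMD_p$ property: definition and transference}

\begin{defi}[\cite{P}]
Let $1<p<\infty$. An operator space $E$ is $OUMD_p$ if, for every
hyperfinite $\M$ with an n.f. tracial state and every filtration of $\M$,
there is a constant $c_p$ such that
\[
\Bigl\|\sum_n\varepsilon_n\,dx_n\Bigr\|_{L_p(\M;E)}
\le c_p\Bigl\|\sum_n dx_n\Bigr\|_{L_p(\M;E)}
\]
for all finite martingale difference sequences and all signs
$\varepsilon_n$.
\end{defi}

The following necessary conditions are known; compare \cite{Mu,Q}.

\begin{lemma}\label{schur}
If $E$ is $OUMD_p$, then $S_p[E]$ is $UMD$. If $S_p[E]$ is $UMD$, there is
a constant $\Lambda$ such that
\begin{equation}\label{sign}
\bigl\|[\sgn(\psi(j)-\varphi(i))\,x_{ij}]\bigr\|_{S_p^n[E]}
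\le\Lambda\bigl\|[x_{ij}]\bigr\|_{S_p^n[E]}
\end{equation}
for all $n$, all $x_{ij}\in E$ and all maps
$\varphi,\psi:\{1,\dots,n\}\to\Z$.
\end{lemma}

\begin{proof}
Apply the definition to $L_\infty[0,1]\otimes\R$, with the dyadic
filtration on the first factor. Since dyadic martingales suffice to test
$UMD$ \cite{HNVW}, the space $L_p(\R;E)$ is $UMD$. It contains every
$S_p^n[E]$ isometrically, so $S_p[E]$ is $UMD$.

If $S_p[E]$ is $UMD$, the Fourier multiplier $\sgn$ has a finite norm
$\Lambda$ on $L_p(\mathbb T;S_p[E])$. Apply it to
$z\mapsto[z^{\psi(j)-\varphi(i)}x_{ij}]$. By unitary invariance, this
function and its image have constant norms, equal to the two norms in
\eqref{sign}.
\end{proof}

The next lemma reproduces the order \eqref{order} around most points of a
finite set.

\begin{lemma}\label{model}
Let $n\ge1$ and $\eta>0$, and let $L\subset\Z$ be finite. There are a
finite nonempty set $\Omega$ with a right action of $\F$, and maps
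$\varphi_l:\Omega\to\Z$ for $l\in L$, such that:
\begin{enumerate}
\item $\omega g\ne\omega$ for all $\omega\in\Omega$ and $1\le|g|\le n$;
\item for all but at most $\eta|\Omega|$ points $\omega$,
\[
\sgn\bigl(\varphi_l(\omega g)-\varphi_k(\omega)\bigr)
=\sgn\bigl(l-k+c(g)\bigr)\qquad(|g|\le n,\ k,l\in L).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B=\{g:|g|\le n\}$, and order $A=B\times L$ by \eqref{order}. For a
letter $\alpha$, put $A_\alpha=A\cap\alpha^{-1}A$. Let $I$ and $I_\alpha$
be the sets of strictly increasing maps from $A$ and from $A_\alpha$ into
$\mathbb N$. Each $f\in I$ gives two elements of $I_\alpha$, namely
$f|_{A_\alpha}$ and $(f\circ\alpha)|_{A_\alpha}$.

We claim that $0$ lies in the closed convex hull of the vectors
\[
\bigl(\delta_{f|_{A_\alpha}}-\delta_{(f\circ\alpha)|_{A_\alpha}}
\bigr)_{\alpha=\mathsf a,\mathsf b}
\in\ell_1(I_{\mathsf a})\oplus\ell_1(I_{\mathsf b}),\qquad f\in I.
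\]
If not, the Hahn--Banach theorem gives bounded real functions
$\chi_\alpha$ on $I_\alpha$ such that
\[
\sum_{\alpha=\mathsf a,\mathsf b}\Bigl(\chi_\alpha(f|_{A_\alpha})
-\chi_\alpha\bigl((f\circ\alpha)|_{A_\alpha}\bigr)\Bigr)\ge1
\qquad(f\in I).
\]
An element of $I_\alpha$ is determined by its range, a subset of
$\mathbb N$ of size $|A_\alpha|$. By Ramsey's theorem there is an infinite
$H\subset\mathbb N$ such that each $\chi_\alpha$ oscillates by at most
$1/3$ on the maps with range in $H$. Any $f\in I$ with range in $H$ now
gives a contradiction.

Fix $\varepsilon>0$. A convex combination with rational coefficients and
norm less than $\varepsilon$ gives a finite family
$(f_\omega)_{\omega\in\Omega}$ in $I$, with repetitions allowed. For
$\alpha=\mathsf a,\mathsf b$ and uniformly distributed $\omega$, the laws
of $f_\omega|_{A_\alpha}$ and $(f_\omega\circ\alpha)|_{A_\alpha}$ are at
$\ell_1$-distance less than $\varepsilon$. Matching equal values as far as
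possible, we get a permutation $\omega\mapsto\omega\alpha$ of $\Omega$
such that
\begin{equation}\label{match}
f_{\omega\alpha}=f_\omega\circ\alpha\quad\text{on }A_\alpha
\end{equation}
for all but at most $\varepsilon|\Omega|$ points $\omega$. These two
permutations define a right action of $\F$. Replacing $\omega$ by
$\omega\alpha^{-1}$ shows that the same assertion holds for the inverse
letters.

Let $g=\alpha_1\cdots\alpha_j\in B$ be reduced. All its final segments lie
in $B$. Applying \eqref{match} $j$ times, we obtain
\[
f_{\omega g}(1,l)=f_{\omega\alpha_1\cdots\alpha_{j-1}}(\alpha_j,l)
=\dots=f_\omega(g,l)\qquad(l\in L)
\]
outside a set of at most $n\varepsilon|\Omega|$ points. Put
$\varphi_l(\omega)=f_\omega(1,l)$. Since $f_\omega$ is strictly
increasing, (2) holds as soon as $n|B|\varepsilon\le\eta$.

Finally, $\F$ is residually finite, so it has a finite quotient $G$ in
which every element of $B\setminus\{1\}$ is nontrivial. Replace $\Omega$
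by $\Omega\times G$ with the diagonal action, and let $\varphi_l$ depend
only on the first coordinate. This gives (1) and preserves (2).
\end{proof}

\begin{prop}\label{transfer}
Let $1<p<q<\infty$, and suppose that \eqref{sign} holds for $E=S_q$. Let
$K\ge1$ be an integer, and let $X=\sum_{g\ne1}x_gg\in\mathbb C[\F]$ be
self-adjoint. For $0\le j<K$, put
\[
s_j=\frac{(2j+1)\pi}K,\qquad Y_j=\sum_{|c(g)|<K}e^{is_jc(g)}x_g\,g .
\]
Then
\begin{equation}\label{key}
\sum_{j=0}^{K-1}\Bigl(\frac{\|Y_j\|_q}{\sin(s_j/2)}\Bigr)^p
\le\bigl(3\Lambda^2K\|X\|_q\bigr)^p .
\end{equation}
\end{prop}

\begin{proof}
Apply Lemma \ref{model} with $L=\{-K,\dots,2K\}$ and $\eta=1/n$. We shall
let $n\to\infty$, keeping $K$ and $X$ fixed. Put $N=|\Omega|$, and let
$\rho:\mathbb C[\F]\to M_N$ be the permutation representation,
$\rho(g)=\sum_\omega e_{\omega,\omega g}$.

Let $Y\in\mathbb C[\F]$ be self-adjoint. By Lemma \ref{model}(1), for each
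$m$ all diagonal entries of $\rho(Y)^m$ equal $\tau(Y^m)$ once $n$ is
large. The matrices $\rho(Y)$ are uniformly bounded. By polynomial
approximation, the diagonal entries of $|\rho(Y)|^q$ therefore tend
uniformly to $\|Y\|_q^q$. The two estimates of Lemma \ref{delta} give
\begin{equation}\label{limit}
\lim_{n\to\infty}N^{-1/p}\|\Delta\rho(Y)\|=\|Y\|_q .
\end{equation}
This applies to $X$, and by Lemma \ref{rise}(1) to each $Y_j$.

Consider
\[
z=\sum_{k,l=0}^{K-1}e_{kl}\otimes\Delta\rho(X)\in S_p^{KN}[S_q^N].
\]
As a matrix with entries in $S_q^N$, it has rows $(k,\omega)$ and columns
$(l,\omega')$. Since $\sum_{k,l}e_{kl}$ is $K$ times a rank one
projection, $\|z\|=K\|\Delta\rho(X)\|$.

Put $h_{k,l}(\omega,\omega')=\sgn(\varphi_l(\omega')-\varphi_k(\omega))$.
Let $z'$ be the image of $z$ under the Schur multiplier with symbol
\[
\tfrac12\,(h_{0,K}-h_{0,-K})\,(h_{k,l}-h_{k,l+K}-h_{k,l-K}).
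\]
Each of the five functions here has the form required in \eqref{sign}.
Hence
\begin{equation}\label{zprime}
\|z'\|\le3\Lambda^2K\|\Delta\rho(X)\|.
\end{equation}

Define $\sigma$ on $\Z+\frac12$ by $\sigma(t)=1$ for $0<t<K$ and
$\sigma(t+K)=-\sigma(t)$. For $|t|<2K$ we have
$\sigma(t)=\sgn t-\sgn(t+K)-\sgn(t-K)$. So if $\omega$ satisfies Lemma
\ref{model}(2) and $1\le|g|\le n$, the value of the symbol at
$((k,\omega),(l,\omega g))$ is
\[
1_{\{|c(g)|<K\}}\,\sigma(l-k+c(g)).
\]
For large $n$, it follows that $z'$ differs from
\[
z''=\sum_{0<|c(g)|<K}x_g\,\bigl[\sigma(l-k+c(g))\bigr]_{k,l=0}^{K-1}
\otimes\Delta\rho(g)
\]
by a bounded number of terms $e_{kl}\otimes\Delta(D\rho(g))$. Here the
matrices $D$ are diagonal, uniformly bounded, and of rank at most $N/n$.
By the first estimate in Lemma \ref{delta},
\begin{equation}\label{error}
\|z'-z''\|=O(n^{-1/q}N^{1/p}).
\end{equation}

It remains to compute $\|z''\|$. Let $s=s_j$. Since $e^{isK}=-1$, the
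function $\sigma(u)e^{-isu}$ has period $K$. Thus, for $t\in\Z+\frac12$,
\[
\sum_{l=0}^{K-1}\sigma(l-k+t)e^{-isl}
=e^{ist}e^{-isk}\sum_{l=0}^{K-1}e^{-is(l+1/2)}
=\frac{e^{ist}}{i\sin(s/2)}\,e^{-isk}.
\]
The vectors $(K^{-1/2}e^{-is_jl})_l$, $0\le j<K$, form an orthonormal
basis of $\mathbb C^K$. In this basis $z''$ is block diagonal, with blocks
$\Delta\rho(Y_j)/(i\sin(s_j/2))$. Hence
\[
\|z''\|^p=\sum_{j=0}^{K-1}
\Bigl(\frac{\|\Delta\rho(Y_j)\|}{\sin(s_j/2)}\Bigr)^p .
\]
Divide by $N$ and let $n\to\infty$. Then \eqref{limit}, \eqref{zprime} and
\eqref{error} give \eqref{key}.
\end{proof}

\section{Main results}

We begin with the positive result. For $S_q$ it is due to Musat, and the
argument is the one in \cite[Appendix]{Q}.

\begin{prop}\label{positive}
Let $1<p<\infty$ and $2p/(p+1)<q<2p$. Then $S_q$ is $OUMD_p$, and so is
$L_q(\N)$ for every von Neumann algebra $\N$ with an n.f. tracial state.
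\end{prop}

\begin{proof}
By \cite{PX}, martingale transforms by signs are bounded on noncommutative
$L_u$-spaces, with a constant depending only on $1<u<\infty$. By Fubini's
theorem, $L_u(\N)$ is $OUMD_u$ with that constant. Taking matrix algebras
for $\N$, we see that $S_u$ is $OUMD_u$. So are its column and row
subspaces $C_u$ and $R_u$, and hence so is $OH=[C_u,R_u]_{1/2}$. Both
$S_2$ and $L_2(\N)$ are operator Hilbert spaces \cite{OH}, so they are
$OUMD_u$ for every $1<u<\infty$.

Now use the coordinates $(x,y)=(1/p,\,2/q-1/p)$. By interpolation, the set
of points at which $S_q$, or $L_q(\N)$, is $OUMD_p$ is convex. We have
shown that it contains both diagonals of the open square $(0,1)^2$, which
correspond to $q=p$ and $q=2$. It therefore contains the open square, and
this is the stated range.
\end{proof}

For the converse, fix an even integer $K\ge4$. For real $s$, put
\[
X_s=\sum_{1\le|g|\le K^2}3^{-|g|/2}e^{isc(g)}g,\qquad
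X_s'=\sum_{\substack{1\le|g|\le K^2\\ |c(g)|<K}}3^{-|g|/2}e^{isc(g)}g .
\]
These elements are self-adjoint, and $\|X_s\|_2^2=4K^2/3$.

\begin{lemma}\label{upper}
$\|X_s\|_\infty\le4K^3+|\cos(s/2)|\,K^4$.
\end{lemma}

\begin{proof}
Let $A_n$ be the matrix on $\ell_2(\F)$ whose $(u,v)$ entry is
$3^{-n/2}e^{isc(u^{-1}v)}$ if $|u^{-1}v|=n$, and $0$ otherwise. In the
right regular representation, $X_s=\sum_{n=1}^{K^2}A_n$. So it suffices to
prove that
\begin{equation}\label{sphere}
\|A_n\|\le2+\tfrac43\sqrt n+\tfrac23\,n\,|\cos(s/2)| .
\end{equation}

Let $T$ be the set of reduced words beginning with $\mathsf a$. It is a
rooted tree in which each vertex has three children. The matrix $A_n$ is
invariant under left translations, and every finite subset of $\F$ has a
left translate in $T$. Thus compressing $A_n$ to $\ell_2(T)$ does not
change its norm. After conjugation by the diagonal unitary
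$(e^{isc(u)})_{u\in T}$, the nonzero entries become
$3^{-n/2}e^{is\,o(1,u,v)}$.

Let $U$ be the isometry of $\ell_2(T)$ given by
$U\delta_u=3^{-1/2}\sum_{v\text{ child of }u}\delta_v$. Let $\Gamma$ have
entries $e^{is\,o(1,u,v)}$ when $u\ne v$ have the same parent, and $0$
otherwise. Its nonzero blocks are Hermitian $3\times3$ matrices with zero
diagonal and off-diagonal entries $e^{\pm is/2}$. Hence
\[
\|\Gamma\|\le2,\qquad U^*\Gamma U=2\cos(s/2)\,1 .
\]

The pairs $(u,v)$ in which one vertex is an ancestor of the other
contribute a matrix dominated entrywise by $U^n+U^{*n}$. Its norm is at
most $2$. For any other pair, let $m$ be the nearest common ancestor, and
let $u_1,v_1$ be the children of $m$ leading to $u,v$. Then
$o(1,u,v)=o(1,u_1,v_1)$ by Lemma \ref{rise}(2). Grouping these pairs by
the distance $k$ from $u_1$ to $u$, we find that they contribute
\[
\frac13\sum_{k=0}^{n-2}U^k\,\Gamma\,U^{*(n-2-k)}.
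\]

Put $P=1-UU^*$, and insert in this sum the decomposition
\[
\Gamma=P\Gamma+UU^*\Gamma P+2\cos(s/2)\,UU^*.
\]
The operators $U^kP$, $k\ge0$, have mutually orthogonal ranges. So the
first term contributes an operator of norm at most $\frac23\sqrt n$. Taking
adjoints, we get the same bound for the second term. The third contributes
at most $\frac23n|\cos(s/2)|$. This proves \eqref{sphere}.
\end{proof}

\begin{lemma}\label{lower}
$|\tau(X_s'X_s^2)|\ge|\cos(s/2)|\,K^6/48$.
\end{lemma}

\begin{proof}
We have
\[
\tau(X_s'X_s^2)=\sum3^{-(|g|+|h|+|k|)/2}\,e^{is(c(g)+c(h)+c(k))},
\]
where the sum is over all triples with $ghk=1$, $|c(g)|<K$ and
$1\le|g|,|h|,|k|\le K^2$. For each of them,
$c(g)+c(h)+c(k)=o(1,g,gh)=\pm\frac12$. The involution
$(g,h,k)\mapsto(g^{-1},k^{-1},h^{-1})$ preserves the set of triples and
the weights, and reverses this sign. Hence
\[
\tau(X_s'X_s^2)=\cos(s/2)\sum3^{-(|g|+|h|+|k|)/2}.
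\]

Let $1\le n,j\le K^2/2$. By Lemma \ref{rise}(3), there are at least $3^n$
words $g$ of length $n$ with $|c(g)|<K$. For each such $g$, there are
$2(n-1)3^{j-1}$ vertices $w$ reached by leaving the geodesic $[1,g]$ at an
interior vertex and moving $j$ steps away from it. Each triple
$(g,g^{-1}w,w^{-1})$ occurs in the sum, with weight $3^{-n-j}$. So the
last sum is at least
\[
\sum_{n,j=1}^{K^2/2}\frac23(n-1)=\frac{K^4}{12}\Bigl(\frac{K^2}2-1\Bigr)
\ge\frac{K^6}{48}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{positive} gives $(1)\Rightarrow(2)$, and Lemma
\ref{schur} gives $(2)\Rightarrow(3)$. Suppose that (3) holds and (1)
fails. The $UMD$ property passes to the dual $S_{p'}[S_{q'}]$, and
$q\le2p/(p+1)$ is equivalent to $q'\ge2p'$. We may therefore assume that
$q\ge2p$. In particular $q>2$ and $q>p$.

By Lemma \ref{schur}, we can apply Proposition \ref{transfer} to
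$X=X_\pi$. Then $Y_j=X'_{\pi+s_j}$. The implied constants below do not
depend on $K$ or $j$. By Lemma \ref{upper}, $\|X\|_\infty\le4K^3$, so
\[
\|X\|_q\le\|X\|_2^{2/q}\|X\|_\infty^{1-2/q}\lesssim K^{3-4/q}.
\]

Let $s=\pi+s_j$ and $\kappa=|\cos(s/2)|=\sin(s_j/2)$. Then
$1\le K\kappa\le(2j+1)\pi/2$. Lemma \ref{upper} gives
$\|X_s\|_\infty\le5\kappa K^4$. By Lemma \ref{lower} and H\"older's
inequality,
\[
\frac{\kappa K^6}{48}\le\|Y_j\|_q\|X_s^2\|_{q'}
\le\|Y_j\|_q\|X_s\|_2^{2/q'}\|X_s\|_\infty^{2/q}
\lesssim\|Y_j\|_q\,\kappa^{2/q}K^{2+6/q}.
\]
Therefore
\[
\frac{\|Y_j\|_q}{\sin(s_j/2)}\gtrsim(K\kappa)^{-2/q}K^{4-4/q}
\gtrsim(2j+1)^{-2/q}\,K\|X\|_q .
\]
Substituting in \eqref{key}, we obtain
\[
\sum_{j=0}^{K-1}(2j+1)^{-2p/q}\lesssim\Lambda^{2p}
\]
for every even $K\ge4$. This is impossible, since $2p/q\le1$.
\end{proof}

The extension to $QWEP$ algebras stated in \cite{Mu} needs the same
restriction on the exponents. Within that range, no $QWEP$ assumption is
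required.

\begin{cor}
Let $1<p,q<\infty$. If $2p/(p+1)<q<2p$, then $L_q(\N)$ is $OUMD_p$ for
every von Neumann algebra $\N$ with an n.f. tracial state. Otherwise
$L_q(\R)$ is not $OUMD_p$.
\end{cor}

\begin{proof}
The first assertion is part of Proposition \ref{positive}. The space
$L_q(\R)$ contains every $S_q^N$ completely isometrically. So if it is
$OUMD_p$, then $S_q$ is $OUMD_p$, and Theorem \ref{main} applies.
\end{proof}

We finish with Ruan's question. The first isometry in the proof is due to
Qiu \cite{Q}.

\begin{cor}
For every $1<p<\infty$, the space $S_p[C]$ is not $UMD$. Hence $C$ is not
$OUMD_p$.
\end{cor}

\begin{proof}
Let $R$ be the row Hilbert space. Put $C(t)=[C,R]_t$, with $C(0)=C$ and
$C(1)=R$. For $\mathbf t\in[0,1]^n$, let $H(\mathbf t)$ be the Haagerup
tensor product $C(t_1)\otimes_h\dots\otimes_hC(t_n)$. We use four standard
facts; see \cite{OH,P,Q}.
\begin{itemize}
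\item $S_p[E]=C(1/p)\otimes_hE\otimes_hC(1-1/p)$.
\item $[H(\mathbf t),H(\mathbf t')]_\theta
=H((1-\theta)\mathbf t+\theta\mathbf t')$, by Kouba's theorem.
\item $C(t)\otimes_hC(t)$ is completely isometric to $C(t)$.
\item $H(t_1,\dots,t_n)$ is isometric to its opposite space, which is
$H(1-t_n,\dots,1-t_1)$.
\end{itemize}
By the last fact, $S_p[C]^*=S_{p'}[R]$ is isometric to $S_{p'}[C]$. So we
may assume that $p\ge2$.

Put $\theta=1/(2p)$ and
$\mathbf t=(2\theta,0,1-2\theta)/(1-\theta)\in[0,1]^3$. As Banach spaces,
$H(0,0,0)$ and $H(1,1,1)$ are the same Hilbert space. Hence,
isometrically,
\[
S_p[C]=[H(\mathbf t),H(0,0,0)]_\theta=[H(\mathbf t),H(1,1,1)]_\theta
=H(3\theta,\theta,1-\theta).
\]
By the last two facts, $S_p[C]$ is isometric to both
\[
Z_0=H(3\theta,\theta,1-\theta,1-\theta)\quad\text{and}\quad
Z_1=H(\theta,\theta,1-\theta,1-3\theta).
\]
If $S_p[C]$ were $UMD$, then so would be
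\[
[Z_0,Z_1]_{1/2}=H(2\theta,\theta,1-\theta,1-2\theta)=S_p[S_{2p}].
\]
This contradicts Theorem \ref{main}. The second assertion follows from
Lemma \ref{schur}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A} H. Araki, \emph{On an inequality of Lieb and Thirring},
Lett. Math. Phys. 19 (1990), 167--170.

\bibitem{DJKR} I. Devetak, M. Junge, C. King and M. B. Ruskai,
\emph{Multiplicativity of completely bounded $p$-norms implies a new
additivity result}, Comm. Math. Phys. 266 (2006), 37--63;
arXiv:quant-ph/0506196.

\bibitem{DS} W. Dicks and Z. \v Suni\'c, \emph{Orders on trees and free
products of left-ordered groups}, arXiv:1405.1676.

\bibitem{GHS} M. G\"o\"os, J. Hirvonen and J. Suomela, \emph{Lower bounds
for local approximation}, arXiv:1201.6675.

\bibitem{H} U. Haagerup, \emph{An example of a non nuclear $C^*$-algebra,
which has the metric approximation property}, Invent. Math. 50 (1979),
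279--293.

\bibitem{HNVW} T. Hyt\"onen, J. van Neerven, M. Veraar and L. Weis,
\emph{Analysis in Banach Spaces, Vol. I}, Springer, 2016.

\bibitem{KS} T. Kemp and R. Speicher, \emph{Strong Haagerup inequalities
for free $R$-diagonal elements}, J. Funct. Anal. 251 (2007), 141--173.

\bibitem{Mu} M. Musat, \emph{On the operator space $UMD$ property for
noncommutative $L_p$-spaces}, arXiv:math/0501033.

\bibitem{NR} S. Neuwirth and \'E. Ricard, \emph{Transfer of Fourier
multipliers into Schur multipliers and sumsets in a discrete group},
Canad. J. Math. 63 (2011), 1161--1187.

\bibitem{Pe} V. Pestov, \emph{On free actions, minimal flows, and a
problem by Ellis}, Trans. Amer. Math. Soc. 350 (1998), 4149--4165.

\bibitem{OH} G. Pisier, \emph{The operator Hilbert space $OH$, complex
interpolation and tensor norms}, Mem. Amer. Math. Soc. 122 (1996),
no.~585.

\bibitem{P} G. Pisier, \emph{Non-commutative vector valued $L_p$-spaces
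and completely $p$-summing maps}, Ast\'erisque 247 (1998).

\bibitem{PX} G. Pisier and Q. Xu, \emph{Non-commutative martingale
inequalities}, Comm. Math. Phys. 189 (1997), 667--698.

\bibitem{Q} Y. Qiu, \emph{On the $OUMD$ property for the column Hilbert
space $C$}, arXiv:1107.4941.

\end{thebibliography}
\end{document}
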